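# Metastability in Two Dimensions and Langer's Nucleation Rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the decay of the false vacuum in (2+1)-dimensional classical scalar field theory coupled to a heat bath, the model in which Alford and Gleiser measured the nucleation barrier. We prove that at low temperature the nucleation time is exponentially distributed, and we determine the rate including its prefactor. The barrier is the energy of the tree-level bounce. The prefactor is Langer's: the product of a friction-dependent growth rate, a translational Jacobian and a renormalized fluctuation determinant. The result holds for every positive friction, for every quartic coupling $0<\lambda<1/3$ and in every sufficiently large box, and it is uniform as the ultraviolet cutoff is removed.

## 1 Introduction

In 1940 Kramers calculated how quickly a damped particle in a heat bath escapes from a potential well [1]. Langer extended the calculation to fields, where the top of the barrier is a critical bubble [2], and Callan and Coleman gave its quantum counterpart [3]. These derivations assume that the metastable phase stays in equilibrium while a steady current crosses the saddle. The assumption has to be justified from the equation of motion, and in two dimensions that equation needs renormalization.

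Alford and Gleiser tested the theory by simulating the renormalized Langevin equation [4]. They found that the tree-level bounce gives the barrier to within a few percent. They had to fit the prefactor, and they left open both its dependence on temperature and friction and the correct form of the one-loop correction. The formal expansion has since been carried to higher orders [5]. In 1+1 dimensions, simulations have found departures from Langer's rate at weak coupling to the bath [6], and have reproduced it once the rate is suitably defined [7].

Proofs have covered less ground. Kramers' formula with inertia is a theorem for finitely many degrees of freedom [8, 9]. For overdamped fields, sharp rates are known in one space dimension [10]. In two dimensions they are known for the overdamped symmetric double well in a box of side $L<2\pi$ [11, 12]. Such a box is too small to hold a bubble, and the saddle is a constant field.

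The closest earlier work is that of Barashkov and Laarne [13], who treat the wave equation in the same small box. They obtain the frequency of crossings of a dividing surface in two and three dimensions. Without a heat bath, they show in two dimensions that almost all crossings are true transitions. With a heat bath, they pose the fraction of successful crossings, the transmission coefficient, as an open problem in every dimension.

We will show that in the model of [4] the probability of no nucleation up to time $t$ is asymptotically $e^{-L^2\Gamma t}$, with $\Gamma$ given by Eq. (2.4). To our knowledge this is the first proof of a sharp nucleation rate through a critical bubble in a field theory requiring renormalization. It also determines the transmission coefficient for this model.

Several ingredients are borrowed. The test function of Sect. 3 is Kramers' and Langer's current-carrying solution, cut off as in [14]. The use of a Laplace-transformed equation follows [15]. Comparing two solutions driven by the same noise is an idea of [16], used in two dimensions in [12]. The new step is to compare the escaping solution with an equilibrium one, whose fluctuations a maximal ergodic inequality controls for all time. Only static estimates are then needed, and these are uniform in the cutoff.

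## 2 The Theoretical Results

In the dimensionless variables of [4], the Hamiltonian on a square torus of side $L$ is

$$H[\phi]=\int\Big(\tfrac12|\nabla\phi|^2+U(\phi)\Big)d^2x,\qquad U=\tfrac12\phi^2+W,\qquad W=-\tfrac16\phi^3+\tfrac{\lambda}{24}\phi^4 ,\tag{2.1}$$

with $0<\lambda<\frac13$. The zeros of $U'$ are $\phi_-=0<\phi_{\max}<\phi_+$, and $U(\phi_+)<0<U(\phi_{\max})$. The temperature is $\theta$, the friction is $\eta>0$, and the total energy is $E(\phi,\pi)=H[\phi]+\frac12\int\pi^2$.

We write $\langle\cdot,\cdot\rangle$ for the $L^2$ pairing. The symbol $\|\cdot\|$ denotes the Sobolev norm $H^{-3}$, of a field or of a pair $(\phi,\pi)$. Distances refer to this norm unless we say otherwise. In it the sublevel sets of $H$ and $E$ are compact.

We use two published facts about $\nabla^2\phi=U'(\phi)$ in the plane.

* **(P1)** Up to translation there is exactly one positive solution vanishing at infinity, the bounce. The kernel of its Hessian is spanned by its two derivatives. This is Theorem 2 of [17] with $p=3$, $q=2$ and $\mu=2\lambda/3$, after rescaling.
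* **(P2)** A bounded solution whose Hessian is nonnegative on compactly supported functions is either constant or a monotone function of one Cartesian coordinate [18].

**Lemma 1.** *For $L\ge L_0(\lambda)$ the following hold on the torus.*

*(a) Among the critical points of $H$ other than $\phi_\pm$, the least energy $B>0$ is attained exactly on the set $\mathcal M$ of translates $\phi_z=\phi_b(\cdot-z)$ of one solution $\phi_b$. These translates are distinct. As $L\to\infty$, $\phi_b$ tends to the bounce, with uniform exponential decay.*

*(b) The Hessian $\mathcal H=-\nabla^2+U''(\phi_b)$ has one negative eigenvalue $-\omega^2$, with normalized eigenfunction $\psi>0$. Its kernel is spanned by $\partial_1\phi_b$ and $\partial_2\phi_b$.*

*(c) Let $\mathcal K_\pm$ consist of $\mathcal M$ and of the fields with $H\le B$ that the gradient flow carries to $\phi_\pm$. These sets are compact, their union is $\{H\le B\}$, and their intersection is $\mathcal M$.*

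*Proof.* Call a critical point other than $\phi_\pm$ a saddle. By the maximum principle a saddle satisfies $0<\phi<\phi_+$. Its lowest Hessian eigenvalue is negative, because either $\phi\equiv\phi_{\max}$ or some $\partial_i\phi$ is a zero mode that changes sign. Let $\psi>0$ be the ground state.

We follow the monotone-flow method of [19]. For small $\epsilon$, the field $\phi+\epsilon\psi$ is a strict subsolution with lower energy than $\phi$. The gradient flow from it increases to a critical point $\phi'$, staying strictly below $\phi'$. If $\phi'$ were a saddle, the flow would stay below a supersolution $\phi'-\epsilon'\psi'$ and could not converge to $\phi'$. Hence $\phi'=\phi_+$. Likewise $\phi-\epsilon\psi$ flows to $0$, so $H[\phi]>0$.

The saddles form a nonempty compact set, so $B>0$ is attained. The set $\{H<B\}$ is the disjoint union of two relatively open basins. If a minimizing saddle had a second negative mode $\psi_1$, the arc $\phi+\epsilon(\psi\cos s+\psi_1\sin s)$, $0\le s\le\pi$, would join these basins inside $\{H<B\}$. So every minimizing saddle has exactly one negative mode.

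Now take minimizing saddles $\phi^{(k)}$ on tori with $L_k\to\infty$. By elliptic estimates they converge locally along subsequences, around any choice of centres. A limit with nonnegative Hessian is $0$ or $\phi_+$. This follows from (P2), since a nonconstant monotone profile would join two zeros of $U'$ with equal values of $U$.

Since $\int U'(\phi^{(k)})=0$, we may translate so that $\phi^{(k)}(0)=\phi_{\max}$. The limit $u$ around the origin then has a compactly supported negative direction. Limits around centres receding from the origin cannot have one, as that would give two negative modes. So outside a large fixed disc $\phi^{(k)}$ is uniformly close to $0$ or uniformly close to $\phi_+$. By comparison, the approach to this constant is exponential.

Pohozaev's identity $\int[U(u)-U(u(\infty))]=0$ excludes $u(\infty)=\phi_+$, the strict global minimum of $U$. By (P1), $u$ is a translate of the bounce. In particular $\phi^{(k)}$ has a single bump, and its translates are distinct.

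Suppose that uniqueness or (b) fails along the sequence. Let $v_k$ be an extra zero mode, or the difference of two minimizing saddles translated to minimize their $L^2$ distance. We may take $v_k$ orthogonal to the $\partial_i\phi^{(k)}$ and scale it so that $\max|v_k|=1$. It solves $(-\nabla^2+q_k)v_k=0$, where $q_k\to U''(u)$ locally and $q_k\ge\frac12$ outside a fixed disc. So $|v_k|$ attains its maximum in that disc and decays exponentially outside it. A subsequential limit is a nonzero zero mode orthogonal to the $\partial_iu$, contradicting (P1).

Finally, every point of $\{H\le B\}\setminus\mathcal M$ flows to $0$ or $\phi_+$. Both basins are relatively open, because on $\{H\le B\}$ our topology agrees with that of $L^2$, in which the flow is continuous and smoothing. This gives (c). ∎

We can now write down the rate. Put

$$\kappa=\sqrt{\omega^2+\eta^2/4}-\eta/2,\qquad J=\tfrac12\int|\nabla\phi_b|^2 .\tag{2.2}$$

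Then $\kappa(\kappa+\eta)=\omega^2$. Also $\langle\partial_i\phi_b,\partial_j\phi_b\rangle=J\delta_{ij}$, since a quarter turn maps $\mathcal M$ to itself.

Let $\mathcal H_0=1-\nabla^2$ and $Q=W''(\phi_b)$. Let $\Pi$ be the rank-three operator for which $\mathcal H+\Pi$ has the eigenvalues $-\omega^2,0,0$ replaced by $1$. The renormalized determinant is

$$\mathcal D=\omega^2\,{\det}_2\big(1+\mathcal H_0^{-1}(Q+\Pi)\big)\,e^{\mathrm{Tr}\,\mathcal H_0^{-1}\Pi},\tag{2.3}$$

where $\det_2(1+T)=\det[(1+T)e^{-T}]$ is defined for Hilbert–Schmidt $T$. Formally, $\mathcal D=|\det'\mathcal H/\det\mathcal H_0|\,e^{-\mathrm{Tr}\,\mathcal H_0^{-1}Q}$. Langer's rate per unit area is

$$\boxed{\ \Gamma=\frac{\kappa}{2\pi}\,\frac{J}{2\pi\theta}\,\mathcal D^{-1/2}\,e^{-B/\theta}\ }\tag{2.4}$$

As $L\to\infty$, the quantities $B$, $J$, $\omega$ and $\mathcal D$ tend to their values for the planar bounce, where $J=B$ by Pohozaev's identity. The first three converge because $\phi_b$ and $\psi$ decay exponentially, uniformly in $L$. For $\mathcal D$, let $a=e^{-\epsilon|x|}$ with $\epsilon$ small. Then $a^{-1}(Q+\Pi)a^{-1}$ converges in operator norm. By the method of images, $a\mathcal H_0^{-1}a$ converges in Hilbert–Schmidt norm, and $\det_2$ is continuous in that norm.

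We will also need coordinates near $\mathcal M$. There the conditions $\langle\phi-\phi_z,\partial_i\phi_z\rangle=0$ define a smooth function $z(\phi)$. With $z=z(\phi)$, put

$$u=\phi-\phi_z,\qquad q=\langle\psi_z,u\rangle,\qquad p=\langle\psi_z,\pi\rangle,\qquad \zeta=(\kappa+\eta)q-p .$$

We claim that, close to $\mathcal M\times\{0\}$ but not on it,

$$E\le B\ \text{ and }\ \phi\in\mathcal K_\pm\quad\Longrightarrow\quad \pm q>0\ \text{ and }\ \pm\zeta>0 .\tag{2.5}$$

To see this, write $u=q\psi_z+u_\perp$. On $\{E\le B\}$ the field $u$ is bounded in $H^1$, so interpolation gives, as $\|u\|\to0$,

$$E-B=\tfrac12\|\pi\|_{L^2}^2-\tfrac12\omega^2q^2+\tfrac12\langle u_\perp,\mathcal Hu_\perp\rangle+o(\|u\|_{H^1}^2).$$

Hence $\|u\|_{H^1}\le C|q|$ and $|p|\le(\omega+o(1))|q|$. Since $\kappa+\eta>\omega$, the signs of $\zeta$ and $q$ agree. Now double $q$, and then shrink $u_\perp$ to zero. This path stays in $\{H\le B\}\setminus\mathcal M$ and ends at $\phi_z+2q\psi_z$, whose basin was identified in Lemma 1. This proves (2.5).

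## 3 The Cutoff Formulation

Let $P=P_\Lambda$ project onto momenta $|k|\le\Lambda$, and let $c_\Lambda=L^{-2}\sum_{|k|\le\Lambda}(1+k^2)^{-1}$. Colons denote Wick ordering with variance $\theta c_\Lambda$. The Langevin equation is

$$\dot\phi=\pi,\qquad \dot\pi=-\mathcal H_0\phi-P:\!W'(P\phi)\!:-\,\eta\pi+\xi,\tag{3.1}$$

where $\xi$ is space-time white noise of strength $2\eta\theta$. It is a finite-dimensional Langevin system together with decoupled free modes.

Wick ordering adds $\frac12\theta c_\Lambda\phi-\frac14\lambda\theta c_\Lambda\phi^2$ to the potential, up to a constant. These are the counterterms of [4], and in the plane they satisfy the renormalization condition imposed there.

Let $\gamma_\theta$ be the free thermal state, the Gaussian measure with covariances $\theta\mathcal H_0^{-1}$ for $\phi$ and $\theta$ for $\pi$. The finite measure

$$m=e^{-V/\theta}\gamma_\theta,\qquad V=\int:\!W(P\phi)\!:,$$

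is invariant. The time-reversed stationary process has generator

$$\mathcal L^*=-\pi\cdot\partial_\phi+\big(\mathcal H_0\phi+P:\!W'(P\phi)\!:-\,\eta\pi\big)\cdot\partial_\pi+\eta\theta\,\partial_\pi^2 .$$

From now on $\lambda$, $\eta$ and $L\ge L_0$ are fixed. All limits $\theta\to0$ are taken along arbitrary cutoffs $\Lambda\ge\theta^{-2}$, and the constants $C,c$ are independent of $\theta$ and $\Lambda$.

We use two standard Gaussian estimates [20, 21]. A polynomial $X$ of degree $d$ obeys $\mathrm{Prob}(|X|>t\|X\|_2)\le Ce^{-ct^{2/d}}$. Under $\gamma_1$, the $W^{-1/4,4}$ norm of each Wick power of $P\phi$ has all moments bounded uniformly in $\Lambda$.

For a uniformly bounded function $g(x)$, put

$$V^g_N=\int\Big(g:\!(P_N\phi)^3\!:+\tfrac\lambda{24}:\!(P_N\phi)^4\!:\Big),$$

Wick ordered at the cutoff $N$. Thus $V=V_\Lambda^{-1/6}$.

**Lemma 2.** *(a) Let $\mathcal C$ be closed, and let $S$ have all its $\gamma_\theta$-moments bounded as $\theta\to0$. Then $\limsup\theta\ln\int_{\mathcal C}|S|\,dm\le-\inf_{\mathcal C}E$.*

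*(b) Under $\gamma_\theta$, $V^g_\Lambda/\theta\to0$ in probability. For each $b>0$ there is a $\delta>0$ such that $\int_{\|\phi\|\le\delta}e^{-bV^g_\Lambda/\theta}d\gamma_\theta$ stays bounded.*

*Proof.* We use Nelson's argument [20]. The cutoff propagators are bounded in every $L^p$ with $p<\infty$, and those at $N\le\Lambda$ differ by $O(N^{-1})$ in $L^2$. So at $\theta=1$ the cubic and quartic parts of $V^g_\Lambda-V^g_N$ have variance $O(N^{-1})$. Scaling gives

$$\gamma_\theta\big(|V^g_\Lambda-V^g_N|>t\big)\le C\exp\Big(-\frac c\theta\min\big\{(t\sqrt N)^{2/3},(t\sqrt N)^{1/2}\big\}\Big).\tag{3.2}$$

The same bound, with $N=1$ on the right, holds for $V^g_\Lambda$ itself. This gives the convergence in (b).

Pointwise, $V_N^g\ge-C(1+\theta^2\ln^2N)$. For large $t$, choose $N$ so that this bound equals $-t/2$. If $N\ge\Lambda$, then $V_\Lambda^g<-t$ is impossible, and otherwise (3.2) applies. In both cases

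$$\gamma_\theta(V^g_\Lambda<-t)\le Ce^{-t^2/\theta}\qquad(t\ge t_0).\tag{3.3}$$

In particular $\int e^{-bV/\theta}d\gamma_\theta\le e^{C_b/\theta}$.

For (a), Hölder's inequality reduces us to $S=1$. By (3.2) and Cauchy–Schwarz, the set $|V-V_N^{-1/6}|>\epsilon$ contributes less than any prescribed $e^{-C/\theta}$ once $N$ is large and fixed. At fixed $N$ the interaction is a polynomial in finitely many modes and is bounded below. The Gaussian large deviation bound and Varadhan's lemma [22] then give (a), with $W(P_N\phi)$ in place of $W(\phi)$ in $E$. Finally let $N\to\infty$, using that $W$ is bounded below and that $\int W(P_N\phi)\to\int W(\phi)$ uniformly on bounded subsets of $H^1$.

For the rest of (b), it suffices to show that $\gamma_\theta(V^g_\Lambda<-t,\ \|\phi\|\le\delta)\le Ce^{-2bt/\theta}$ for all $t>0$. For $t$ below a small $t_1$ this follows from the bound on $V^g_\Lambda$ stated after (3.2). For $t$ above a large $t_2$ it follows from (3.3). For $t_1\le t\le t_2$, fix $N$ so large that (3.2) at $t_1/2$ is below $Ce^{-2bt_2/\theta}$. Then take $\delta$ and $\theta$ so small that $|V_N^g|\le t_1/2$ on the ball. ∎

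Let $\mathcal N_r$ be the set of states whose field lies at distance less than $r$ from $\mathcal K_-$. The origin is a strict local minimum of $E$, and $H>0$ on $\mathcal K_-\setminus\{0\}$. By compactness, for small $r$ the origin is the only minimizer of $E$ on the closure of $\mathcal N_{4r}$. Fix such an $r$. Lemma 2 gives

$$\big\|\,m|_{\mathcal N_{4r}}-\gamma_\theta\big\|_{\rm TV}\to0 .\tag{3.4}$$

So the free thermal state is asymptotically the Gibbs state restricted to the false vacuum.

We next compute the flux through the bubble. Put $j=L^2\Gamma$, and define

$$\ell(u,\pi)=\frac{\langle\psi,(\kappa+\eta)u+\pi\rangle}{2\kappa+\eta},\qquad e=(\psi,\kappa\psi).$$

Here $e$ is the growing mode at $\phi_b$, and $\ell$ measures its amplitude, with $\ell(e)=1$.

**Lemma 3.** *For each $n\ge1$ there are smooth functions $0\le f\le1$, supported in $\mathcal N_{r/2}$ and equal to $1$ on a fixed neighbourhood of the origin, such that*

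$$\big\|\,j^{-1}(\mathcal L^*f)\,m-k_n(\nu_+-\nu_-)\big\|_{\rm TV}\to0\quad(\theta\to0),\tag{3.5}$$

*where $k_n\to1$ as $n\to\infty$. Here $\nu_\pm$ is the law of a uniformly random translate of $(\phi_b,0)+\sqrt\theta\,\Xi$. The law $\hat\nu_\pm$ of $\Xi$ does not depend on $\theta$ or $\Lambda$, and it is absolutely continuous with respect to $\gamma_1$. Under it, $\ell(\Xi)$ is the sum of a variable in $\pm[n/\eta,(n+1)/\eta]$ and a centred Gaussian whose variance is independent of $n$.*

*Proof.* Let $\beta(y)$ be smooth and even, equal to $1$ on $[-n,n]$, and decreasing to $0$ on $[n,n+1]$. Let $F$ decrease from $1$ to $0$ with $F'=-Z_n^{-1}\beta\,e^{-\kappa y^2/2\eta}$. Then $Z_n\to\sqrt{2\pi\eta/\kappa}$, and

$$\eta F''+\kappa yF'=-\eta Z_n^{-1}\beta'(y)\,e^{-\kappa y^2/2\eta}.\tag{3.6}$$

Let $d=\|(\phi-\phi_{z(\phi)},\pi)\|$, with $d=\infty$ far from $\mathcal M$, and let $\delta$ be small. Choose a smooth cutoff $\vartheta$ equal to $1$ for $d\le\delta$ and to $0$ for $d\ge2\delta$. The sets $\{E\le B,\ \phi\in\mathcal K_\pm,\ d\ge\delta\}$ are compact and disjoint. Choose $0\le G\le1$, with bounded derivatives and support in $\mathcal N_{r/2}$, equal to $1$ near the minus set and to $0$ near the plus set. Define

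$$f=\vartheta\,F(\zeta/\sqrt\theta)+(1-\vartheta)\,G .$$

By (2.5), for small $\theta$ the function $f$ is locally constant on a fixed neighbourhood of $\{E\le B,\ d\ge\delta\}$. By Lemma 2(a), the region $d\ge\delta$ therefore contributes $O(e^{-(B+c)/\theta})$ to $\int|\mathcal L^*f|\,dm$, which is negligible.

In the region $d<\delta$ we introduce collective coordinates [23]. Let $\rho$ be a smooth probability density supported in the unit disc, and let $s_i=(\theta J)^{-1/2}\langle\phi-\phi_z,\partial_i\phi_z\rangle$. Insert the identity

$$1=\int d^2z\,\rho(s)\,|\det\partial_zs| ,$$

integrated over a small fixed disc about $z(\phi)$. On the support of $\rho$ we have $|z-z(\phi)|\le C\sqrt\theta$, and the Jacobian is $(J/\theta)(1+O(\|\phi-\phi_z\|))$. By translation invariance we may take $z=0$ and multiply by $L^2$.

Write $(\phi,\pi)=(\phi_b,0)+\sqrt\theta(\chi,\varpi)$. The Cameron–Martin formula and the bounce equation turn $m$ into

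$$e^{-B/\theta}\,e^{-I}\,e^{-V^g_\Lambda(\sqrt\theta\chi)/\theta}\,e^{\epsilon_\Lambda}\,\gamma_1(d\chi\,d\varpi),\qquad I=\tfrac12\int Q:\!\chi^2\!:,$$

with $g=W'''(P\phi_b)/6$. The term $\epsilon_\Lambda$ collects the cutoff errors and has degree two in $\chi$. It tends to zero in $L^2(\gamma_1)$, since $(1-P)\phi_b$ decays faster than any power of $\Lambda$. Hence $e^{\epsilon_\Lambda}\to1$ in every $L^p(\gamma_1)$.

For the rest of this proof let $q=\langle\psi,\chi\rangle$, $p=\langle\psi,\varpi\rangle$ and $y=(\kappa+\eta)q-p$. Since $\psi\perp\partial_i\phi_b$, changing $z$ by $\Delta z$ changes $\zeta$ by only $O((d+|\Delta z|)\,|\Delta z|)$. So $\zeta/\sqrt\theta-y$ is bounded and tends to zero pointwise.

The linear part of $\mathcal L^*\zeta$ is $\sqrt\theta(\omega^2q-\kappa p)=\sqrt\theta\,\kappa y$. The remainder consists of Wick squares and cubes tested against smooth functions, the quadratic term from the motion of $z(\phi)$, and cutoff errors. It is $O(\theta)$ in every $L^p(\gamma_1)$. Thus $\mathcal L^*f$ tends to the right side of (3.6), is bounded in every $L^p(\gamma_1)$, and vanishes unless $|y|\le n+C$.

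To pass to the limit we use the identity

$$p^2-\omega^2q^2+\frac\kappa\eta y^2=\frac{\kappa+\eta}{\eta}(y-\eta q)^2 .\tag{3.7}$$

For $A>\kappa/\eta$, it shows that $\langle\chi,\mathcal H\chi\rangle+\langle\varpi,\varpi\rangle+A(y^2+|s|^2)$ is coercive on $H^1\times L^2$. Hence $e^{-I-A(y^2+|s|^2)/2}$ lies in $L^{p_0}(\gamma_1)$ for some $p_0>1$. So does $e^{-I}$ restricted to bounded $y$ and $s$.

Choose $\delta$ by Lemma 2(b) for an exponent larger than the conjugate of $p_0$. Hölder's inequality then gives uniform integrability. The density of $(\mathcal L^*f)m$, divided by $L^2(J/\theta)e^{-B/\theta}$, therefore converges in $L^1(\gamma_1)$ to

$$-\eta Z_n^{-1}\beta'(y)\,e^{-\kappa y^2/2\eta}\,\rho(s)\,e^{-I}.\tag{3.8}$$

Let $\hat\nu_\pm$ be the normalized parts of (3.8) on $\pm y>0$.

Let $\tilde\gamma$ be $\gamma_1$ with field covariance $(\mathcal H+\Pi)^{-1}$. Under it, $q,p,s_1,s_2$ are independent standard Gaussians. Gaussian integration gives

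$$e^{-I}\gamma_1=\omega\,\mathcal D^{-1/2}\,e^{[(1+\omega^2)q^2+|s|^2]/2}\,\tilde\gamma .$$

The $s$ integral yields $1/2\pi$. By (3.7), $q-y/\eta$ is then a centred Gaussian of variance $1/\eta(\kappa+\eta)$, independent of $y$. Each part of (3.8) has mass

$$\frac{\omega\,\mathcal D^{-1/2}}{(2\pi)^2}\,\frac{\eta}{Z_n}\sqrt{\frac{2\pi}{\eta(\kappa+\eta)}}\ \longrightarrow\ \frac{\kappa\,\mathcal D^{-1/2}}{(2\pi)^2}\qquad(n\to\infty).$$

This proves (3.5). Finally,

$$\ell=\frac y\eta+\frac{2(\kappa+\eta)}{2\kappa+\eta}\Big(q-\frac y\eta\Big),$$

which gives the last assertion. ∎

## 4 The Dynamical Analysis and Results

A nucleation criterion is a closed set $\mathcal T$ of fields that contains $\phi_+$ in its interior and is disjoint from $\mathcal K_-$. Any small ball about $\phi_+$ is an example. Let $\tau$ be the first time at which $\phi\in\mathcal T$.

**Theorem.** *Let $0<\lambda<\frac13$, $\eta>0$ and $L\ge L_0(\lambda)$. Start (3.1) in the state $\gamma_\theta$. Then, for every nucleation criterion,*

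$$\lim_{\theta\to0}\ \sup_{\Lambda\ge\theta^{-2}}\ \sup_{t\ge0}\ \Big|\mathrm{Prob}(\tau>t)-e^{-L^2\Gamma t}\Big|=0,$$

*with $\Gamma$ given by (2.4).*

In particular, the cutoff may be removed before the temperature is lowered. By (3.4), one may also start from the restricted Gibbs state.

Decrease $r$ so that the closure of $\mathcal N_{4r}$ misses $\mathcal T$. Let $\tau_1,\tau_2,\tau_3$ be the exit times from $\mathcal N_r,\mathcal N_{2r},\mathcal N_{4r}$, and let $\tau_4=\tau$. In this section an error $o(1)$ in a probability or an expectation vanishes when first $\theta\to0$ and then $n\to\infty$.

We first show what becomes of the two parts of the flux.

**Lemma 4.** *(a) A solution started from $\nu_+$ has $\tau\le C\ln(1/\theta)$ with probability $1-o(1)$.*

*(b) A solution $X$ started from $\nu_-$ can be coupled to a solution $Y$ started from $\gamma_\theta$ so that $\tau_1(Y)\le\tau_2(X)\le\tau_3(Y)$ with probability $1-o(1)$.*

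*Proof.* Let $|\cdot|$ denote the norm of $\mathcal Y=H^{3/4}\times H^{-1/4}$.

*Step 1: the equilibrium solution.* Define

$$R(\phi,\pi)=\|P\phi\|_{W^{-1/4,4}}+\|:\!(P\phi)^2\!:\|_{W^{-1/4,4}}+\|\pi\| .$$

Lemma 2 gives $\int_{\mathcal N_{4r}}R\,dm\le C\sqrt\theta$. The maximal ergodic inequality [24] states that a nonnegative stationary sequence $g_k$ obeys

$$m\Big(\sup_N\frac1N\sum_{k<N}g_k>\alpha\Big)\le\frac1\alpha\int g_0\,dm .$$

Apply it to the integrals of $R\,\mathbf 1_{\mathcal N_{4r}}$ over unit time intervals, with $\alpha=\sqrt{n\theta}$, and use (3.4). With probability $1-o(1)$ we obtain $\|Y_0\|\le\sqrt{n\theta}$ and

$$\int_0^tR(Y_s)\,ds\le\sqrt{n\theta}\,(1+t)\qquad\text{for all }t\le\tau_3(Y).\tag{4.1}$$

On this event the field of $Y$ has norm at most $\sqrt{n\theta}(2+t)$ for $t\le\tau_3(Y)$. In particular $\tau_1(Y)>\theta^{-1/4}$ for small $\theta$.

*Step 2: the coupling.* Condition on the translation and take it to be zero. Up to an error $1/n$ in total variation, the density of $\hat\nu_\pm$ relative to $\gamma_1$ depends on finitely many Fourier modes. Resample these modes from $\gamma_1$ to obtain $\Xi'\sim\gamma_1$. Put

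$$X_0=(\phi_b,0)+\sqrt\theta\,\Xi,\qquad Y_0=\sqrt\theta\,\Xi',$$

and drive both solutions with the same noise.

The difference $\Xi-\Xi'$ is a trigonometric polynomial whose law is independent of $\theta$. By Lemma 3, with probability $1-o(1)$,

$$|\Xi-\Xi'|\le C_n,\qquad \pm\ell(\Xi-\Xi')\ge n/2\eta .\tag{4.2}$$

We work from now on where (4.1) and (4.2) hold.

Write $X-Y=\mathbf w=(w,\dot w)$, and let $\varphi$ be the projected field of $Y$. The noise cancels, leaving

$$\ddot w+\eta\dot w+\mathcal H_0w+PW'(Pw)=-P\Big[\big(\tfrac\lambda2:\!\varphi^2\!:-\,\varphi\big)Pw+\tfrac\lambda2\varphi\,(Pw)^2\Big].\tag{4.3}$$

We have the embeddings $H^{3/4}\subset L^8\cap W^{1/4,4}$ and $H^{1/4}\subset L^{8/3}$. With the fractional Leibniz rule they give

$$\|w^kv\|_{W^{1/4,4/3}}\le C\|w\|_{H^{3/4}}^k\|v\|_{H^{1/4}}\qquad(k=1,2).$$

By duality, the right side of (4.3) has $H^{-1/4}$ norm at most $CR(Y)(|\mathbf w|+|\mathbf w|^2)$.

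The same embeddings show that $W'$ is locally Lipschitz from $H^{3/4}$ to $L^2$. They also show that, for bounded $|\mathbf w|$, replacing $PW'(Pw)$ by $W'(w)$ costs at most $C\Lambda^{-1/4}\le C\sqrt\theta$ in $H^{-1/4}$. So while $|\mathbf w|$ is bounded and $t\le\tau_3(Y)$,

$$\ddot w+\eta\dot w-\nabla^2w+U'(w)=\mathfrak f,\qquad\int_0^t\|\mathfrak f\|_{H^{-1/4}}\,ds\le C\sqrt{n\theta}\,(1+t).\tag{4.4}$$

*Step 3: leaving the saddle.* Write $\mathbf u=\mathbf w-(\phi_b,0)=\alpha e+\mathbf u'$, with $\alpha=\ell(\mathbf u)$. The linearized flow multiplies $\alpha$ by $e^{\kappa t}$. By Lemma 1(b) and the spectral theorem, it is uniformly bounded on $\ker\ell$, both in $\mathcal Y$ and in the energy space $\mathcal E=H^1\times L^2$. The zero modes are bounded because $\eta>0$. The nonlinear remainder has $L^2$ norm $O(|\mathbf u|^2)$.

Put $a(t)=|\alpha(0)|e^{\kappa t}$. Fix a small $\delta>0$ and define $T_1$ by $a(T_1)=\delta$, so that $T_1\le C\ln(1/\theta)$. As long as $t\le T_1$ and

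$$|\mathbf u|\le3|e|\,a+\theta^{1/3},$$

Duhamel's formula and (4.4) give

$$|e^{-\kappa t}\alpha(t)-\alpha(0)|\le C\big(\sqrt{n\theta}+\delta|\alpha(0)|+\theta^{2/3}\big),\qquad|\mathbf u'(t)|\le Ca(t)^2+C_n\sqrt\theta\ln(1/\theta).$$

By (4.2), the first bound is below $|\alpha(0)|/2$ for small $\delta$, large $n$ and small $\theta$. The assumed inequality is then strictly improved, so it holds up to $T_1$.

The nonlinear contribution to $\mathbf u'(T_1)$ is $O(\delta^2)$ in $\mathcal E$. The other contributions tend to zero in $\mathcal Y$. Hence $\mathbf w(T_1)$ is at vanishing $\mathcal Y$-distance from a point

$$x=(\phi_b,0)+\alpha e+O_{\mathcal E}(\delta^2),\qquad\delta/2\le\pm\alpha\le2\delta .$$

Its energy is $B-\frac12\eta\kappa\alpha^2+O(\delta^3)\le B-c\delta^2$. By (2.5) its field lies in $\mathcal K_\pm$.

*Step 4: the descent.* The set $\mathcal C_\pm=\{\phi\in\mathcal K_\pm,\ E\le B-c\delta^2\}$ is compact in $\mathcal Y$. It is invariant under (4.4) with $\mathfrak f=0$, since the energy decreases and the orbit cannot cross $\mathcal M$. That flow is continuous in $\mathcal Y$ and satisfies $\int_0^\infty\|\dot w\|_{L^2}^2dt<\infty$. So every limit point of an orbit is a static solution, which must be $(\phi_\pm,0)$.

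By compactness, for each $\delta'>0$ all these orbits enter the $\delta'$-ball about $(\phi_\pm,0)$ within a bounded time. By (4.4) and Gronwall's inequality, $\mathbf w$ follows the orbit of $x$ over that time with vanishing error. Thus

$$|\mathbf w(T)-(\phi_\pm,0)|\le2\delta'\qquad\text{for some }T\le C\ln(1/\theta).$$

The field of $Y$ is still negligible at time $T$, so (a) follows. In the minus case, taking $\delta$ small also ensures that $X$ and $Y$ stay in $\mathcal N_r$ up to time $T$.

*Step 5: synchronization.* In the minus case we return to the exact equation (4.3). The free damped flow decays like $Ce^{-ct}$ in $\mathcal Y$. While $|\mathbf w|\le1$, Gronwall's inequality gives

$$|\mathbf w(t)|\le C\delta'\exp\Big(-c(t-T)+C\int_T^t\big(|\mathbf w|+R(Y)\big)ds\Big).$$

By (4.1), $\int_T^tR\le\sqrt{n\theta}(1+T)+\sqrt{n\theta}(t-T)$, and the first term tends to zero. For small $\delta'$ and $\theta$ we conclude that

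$$|\mathbf w(t)|\le C\delta'e^{-c(t-T)/2}\le r/2\qquad\text{for all }T\le t\le\tau_3(Y).$$

This proves (b). ∎

*Proof of the Theorem.* Fix $\sigma>0$ and put

$$h_i(x)=\mathbb E_x\,e^{-\sigma j\tau_i},\qquad a_i=\int h_i\,d\gamma_\theta,\qquad b_i=\int h_i\,d\nu_- .$$

Let $\mathsf P_t$ be the transition semigroup. By the Markov property, for small $t$,

$$|\mathsf P_th_i-e^{\sigma jt}h_i|(x)\le C\,\mathrm{Prob}_x(\tau_i\le t).$$

Starting from the support of $f$, the event $\tau_i\le t$ requires $\int_0^t\|\pi\|\,ds\ge r/2$. By stationarity and Chebyshev's inequality this has $m$-measure $O(t^2)$ at fixed $\theta$ and $\Lambda$.

We may therefore differentiate $\int f\,\mathsf P_th_i\,dm=\int h_i\,\mathsf P^*_tf\,dm$ at $t=0$. Itô's formula for the reversed process gives the exact identity

$$\sigma j\int fh_i\,dm=\int h_i\,\mathcal L^*f\,dm .$$

By (3.4), the integral on the left is $a_i+o(1)$. Since $j$ is exponentially small, Lemma 4(a) gives $\int h_i\,d\nu_+=1-o(1)$. Lemma 3 then yields

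$$\sigma a_i+b_i=1+o(1),\qquad i=1,\dots,4.\tag{4.5}$$

Because $\tau_1\le\dots\le\tau_4$, both $a_i$ and $b_i$ are nonincreasing in $i$. By (4.5), all the $a_i$ must then agree up to $o(1)$, and so must all the $b_i$. Lemma 4(b) gives

$$a_3-o(1)\le b_2\le a_1+o(1).$$

Hence $a_i=b_i+o(1)$, and (4.5) becomes $a_4=(1+\sigma)^{-1}+o(1)$.

The quantity $a_4$ does not depend on $n$, so $\mathbb E\,e^{-\sigma j\tau}\to(1+\sigma)^{-1}$ as $\theta\to0$. Thus $j\tau$ converges in law to a unit exponential variable. The convergence of the distribution functions is uniform in $t$ because the limit is continuous. It is uniform in $\Lambda$ because the sequence of cutoffs was arbitrary. ∎

## 5 Conclusions

We have proved that the renormalized (2+1)-dimensional Langevin equation nucleates at Langer's rate at low temperature. The tree-level barrier that Alford and Gleiser measured is the exact leading exponent, and the prefactor that they fitted is

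$$A=\frac{\kappa J}{4\pi^2\theta\sqrt{\mathcal D}} .$$

This answers their questions about the prefactor. It grows like $1/\theta$ because of the two translation modes. The full one-loop correction is the determinant (2.3) about the tree-level bounce, so no bounce of an effective potential is needed. Friction enters only through the transmission coefficient

$$\frac\kappa\omega=\sqrt{1+\frac{\eta^2}{4\omega^2}}-\frac{\eta}{2\omega}.$$

The theorem is asymptotic. It gives no error bound at the temperatures simulated in [4], and it does not determine the two-loop coefficient $B_2$ discussed there. It concerns the distribution of the nucleation time rather than its mean, and it uses a momentum cutoff rather than a lattice. The rate per unit area has a limit as $L\to\infty$, but we take that limit after $\theta\to0$.

Three extensions remain open: infinite volume at fixed temperature, friction that vanishes with the temperature, and three space dimensions.
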